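# Random Codes Attain the Minimum Error Probability of Every Binary Symmetric Channel Above the Critical Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for the binary symmetric channel with any crossover probability and at every rate between the critical rate and capacity, the minimum error probability is $1+o(1)$ times that of a random code. At fixed error probability, the largest code is $1+o(1)$ times as large as the largest random code. These results determine the constant left open between the random-coding bound and the meta-converse. They extend to $q$-ary channels with errors and erasures and, near capacity, to asymmetric binary-input channels. They follow from a covering inequality: Hamming balls of linear radius and total density $\lambda$ leave at least a fraction $e^{-\lambda}-o(1)$ of the space uncovered. The same inequality gives the exact asymptotics of lossy compression of an equiprobable binary source.

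## I. Introduction

The minimum average error probability $P_e^*(n,M)$ of a code with $M$ codewords over $n$ uses of a channel $W$ is usually located between two bounds. The upper bound is the error probability $P_{\rm rc}(n,M)$ of a random code. The lower bound is the meta-converse of Polyanskiy, Poor and Verdú [1, Th. 27],

$$P_{\rm mc}(n,M)=\inf_{P_X}\sup_{Q_Y}\ \alpha_{1/M}\bigl(P_X\times W^n,\ P_X\times Q_Y\bigr),\tag{1}$$

where $\alpha_\beta(P_0,P_1)$ is the least error under $P_0$ of a test whose error under $P_1$ is at most $\beta$. Vazquez-Vilar, Guillén i Fàbregas and Verdú [2] showed that, for symmetric channels, the codes attaining this bound are the generalized quasi-perfect codes. Such codes are scarce, and their result leaves open how well the best code performs when none exists.

For the binary symmetric channel (BSC) above the critical rate, Elias [3] determined $P_e^*$ up to a constant factor. Dobrushin [4] and Altuğ and Wagner [5] did the same for wider classes of symmetric channels. Honda [6] obtained the exact asymptotics of the random-coding error probability. At fixed error probability, Moulin [7] determined the logarithm of the largest code size to within a few nats. None of these works decides whether a well-designed code can beat a random code by a constant factor.

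We show that it cannot, for every BSC and every rate between the critical rate and capacity. The converse that we need goes beyond (1), because it must show that decoding spheres overlap, and by how much. We prove that no arrangement of Hamming balls of linear radius covers asymptotically more space than a random one.

The Euclidean form of this covering question goes back to Erdős, Few and Rogers [8]. Hoehner and Kur [9] answered it for antipodal families of $e^{o(\sqrt n)}$ spherical caps using Šidák's inequality. Mulgund [10] proved related comparisons for Gaussian maxima. We do not use Gaussian tools. We view the distances from the output to the codewords as competing particles, in the spirit of Ruzmaikina and Aizenman [11] and Arguin and Aizenman [12]. Those works treat independent or Gaussian-generated increments, whereas here the code may impose arbitrary dependencies. Lemma 2 is an analogue of Talagrand's positivity principle [13], and the final summation is a familiar device of Poisson approximation [14]. The main new step is Lemma 6.

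Section II states the covering inequality. Section III derives from it the asymptotic optimality of random codes. Section IV treats channels with errors and erasures and computes the constants for the BSC. Section V concerns lossy compression, and Section VI discusses the scope of the results. The covering inequality is proved in the Appendix. Logarithms are natural.

## II. Partial Coverings

We identify binary words of length $n$ with subsets of $\{1,\dots,n\}$, and denote by $\mathcal J_k$ the set of words of weight $k$. A Hamming ball centered at $x$ meets $\mathcal J_k$ in a *cap*

$$B=\{y\in\mathcal J_k:\ |x\cap y|\ge r\},\qquad r\in\mathbb Z .$$

The *cells* and the *odds ratio* of this cap are

$$n_{11}=r,\quad n_{10}=|x|-r,\quad n_{01}=k-r,\quad n_{00}=n-|x|-k+r,\qquad \zeta=\frac{n_{11}n_{00}}{n_{10}n_{01}} .$$

**Definition 1.** A cap is *$\delta$-regular* if its four cells are at least $\delta n$ and $\zeta\ge1+\delta$.

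Let $Y$ be uniform on $\mathcal J_k$, and call $\ell=|x\cap Y|-r$ the *level* of the cap. The hypergeometric ratio $\mathbb P[\ell=j+1]/\mathbb P[\ell=j]$ decreases in $j$. It is at least $1/\zeta$ at $j=-1$ and at most $1/\zeta$ at $j=0$. Therefore

$$\mathbb P[\ell\ge1]\le\zeta^{-1}\,\mathbb P[Y\in B],\qquad \mathbb P[\ell=j]\le\zeta^{-j}\,\mathbb P[Y\in B]\quad(j\in\mathbb Z).\tag{2}$$

**Theorem 1.** *For every $\delta>0$ there is a sequence $\varepsilon_n\to0$ such that, for every $k$ and every finite family of $\delta$-regular caps $B_x\subset\mathcal J_k$,*

$$\mathbb P\Bigl[Y\notin\bigcup_xB_x\Bigr]\ \ge\ e^{-\lambda}-\varepsilon_n,\qquad\text{where }\lambda=\sum_x\mathbb P[Y\in B_x].$$

*Proof.* See the Appendix. ∎

The caps may have different sizes. The union bound gives only $1-\lambda$, and independently placed small caps attain $e^{-\lambda}$ in the limit.

## III. Asymptotic Optimality of Random Codes

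Consider a memoryless channel $W$ with finite alphabets $\mathcal X,\mathcal Y$ and capacity $\mathsf C$. Messages are equiprobable and decoding is maximum likelihood. We define $P_{\rm rc}(n,M)$ as the average error probability of $M$ independent codewords with a common distribution on $\mathcal X^n$, minimized over that distribution. The largest $M$ with $P_e^*(n,M)\le\epsilon$ is $M^*(n,\epsilon)$. The quantities $M_{\rm rc}(n,\epsilon)$ and $M_{\rm mc}(n,\epsilon)$ are defined likewise.

**Definition 2.** The channel is *symmetric* if a finite group acts on $\mathcal X$ and $\mathcal Y$, transitively on $\mathcal X$, with $W(gy|gx)=W(y|x)$. It is *admissible* if

1. it has binary input or is symmetric, and
2. there are outputs $y_0,y_1$, both of positive probability under every input, such that $W(y_1|x)/W(y_0|x)$ takes exactly two values as $x$ ranges over $\mathcal X$.

We write $e^\theta>1$ for the quotient of these two values and $\mathcal X_1$ for the set of inputs giving the larger one. Every binary-input channel with positive entries and positive capacity is admissible. For symmetric channels, $E_0(\rho)$ is Gallager's function with uniform input, and $R_{\rm cr}=E_0'(1)$ is the critical rate.

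Fix a code $\mathcal C$ of size $M$, and let $N_\tau(y)$ be the number of codewords with $W^n(y|x)\ge\tau$. Since $\sum_y\int_0^\infty N_\tau(y)\,d\tau=M$,

$$P_e(\mathcal C)=\frac1M\sum_y\int_0^\infty\bigl(N_\tau(y)-1+\mathbf 1\{N_\tau(y)=0\}\bigr)\,d\tau.\tag{3}$$

Let $\mathcal G$ be the group generated by the coordinate permutations and, if $W$ is symmetric, by the channel symmetries acting on each coordinate. Let $X\sim P_X$ be a uniform codeword moved by a uniform element of $\mathcal G$. For symmetric channels, $P_X$ is uniform on $\mathcal X^n$. The average of $N_\tau$ over the $\mathcal G$-orbit of $y$ is

$$\lambda_\tau(y)=M\,\mathbb P[W^n(y|X)\ge\tau].$$

We use the notation

$$\langle h(\lambda)\rangle=\frac1M\sum_y\int_0^\infty h(\lambda_\tau(y))\,d\tau,\qquad \psi(\lambda)=\lambda-1+e^{-\lambda}.$$

Averaging (3) over $tM$ independent codewords with law $P_X$ gives

$$P_{\rm rc}(n,tM)\le\langle\psi(t\lambda)/t\rangle\tag{4}$$

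whenever $tM$ is a positive integer.

The meta-converse has a similar form. By [2, Lemma 1], the trade-off in (1) is the supremum over $\gamma\ge0$ of $\sum_y\bigl(\mathbb E\min\{W^n(y|X),\gamma Q_Y(y)\}-\gamma Q_Y(y)/M\bigr)$. Optimizing each $\gamma Q_Y(y)$ separately gives $\langle(\lambda-1)_+\rangle$. For symmetric channels the uniform input minimizes this expression, by convexity, so

$$P_{\rm mc}(n,M)=\langle(\lambda-1)_+\rangle.\tag{5}$$

Thus (1) amounts to the union bound in (3). The next lemma uses Theorem 1 in its place.

**Lemma 1.** *Let $W$ be admissible and $R_0>0$. Let $\rho=0$ or, if $W$ is symmetric, let $\rho\in[0,1)$. There are $c>0$ and $\varepsilon'_n\to0$ such that, for large $n$, every code with $M\ge e^{nR_0}$ distinct codewords satisfies*

$$P_e(\mathcal C)\ \ge\ \langle\psi(\lambda)\rangle-\varepsilon_n'\langle\min\{1,\lambda\}^2\rangle-M^\rho e^{-nE_0(\rho)-cn},$$

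*where $E_0(0)=0$.*

*Proof.* Put $s=1/(1+\rho)$. Choose $\beta\in(1/2,s)$ and $\alpha\in(1/\beta,2)$, so that $\alpha-1>\rho$.

A *fiber* is a set of outputs that agree in the positions and values of all letters other than $y_0,y_1$, and have the same number of letters $y_1$. Each orbit is a union of fibers. Among the remaining positions, let $x'$ be the set where $x_i\in\mathcal X_1$ and $y'$ the set where $y_i=y_1$. On a fiber, $W^n(y|x)=A\,e^{\theta|x'\cap y'|}$, with $A$ depending only on $x$ and the fiber. If $A>0$, the set $\{y:W^n(y|x)\ge\tau\}$ is therefore a cap with $r=\lceil\theta^{-1}\log(\tau/A)\rceil$.

Call this cap *good* if its cells are at least $\delta n$ and its odds ratio is at least $e^{\beta\theta}$. Here $\delta<e^{\beta\theta}-1$ is a small constant chosen below. Let $\lambda'_\tau(y)$ be the contribution to $\lambda_\tau(y)$ of the caps that are not good.

On each fiber, apply Theorem 1 to the good caps and the union bound to the others. Then apply Jensen's inequality over the fibers of an orbit. The orbit average of $\mathbf 1\{N_\tau=0\}$ is at least $e^{-\lambda}-\varepsilon_n-\lambda'$, for a null sequence that we may take with $\varepsilon_n\ge1/n$. It is also at least $1-\lambda\ge e^{-\lambda}-\lambda^2$. Define

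$$h(\lambda)=\min\{1,\lambda\}^\alpha,\qquad \Theta=\frac1M\sum_y\int_0^\infty\lambda'_\tau\min\{1,\lambda_\tau\}^{\alpha-1}d\tau .$$

Using the second estimate where $\lambda\le\sqrt{\varepsilon_n}$ and the first elsewhere, (3) gives

$$\langle\psi(\lambda)\rangle-P_e(\mathcal C)\le\varepsilon_n^{1-\alpha/2}\langle h(\lambda)\rangle+\sqrt n\,\Theta.\tag{6}$$

By (2), $\lambda_{\tau e^\theta}\le e^{-\beta\theta}\lambda_\tau+\lambda'_\tau$. Consequently

$$h(\lambda_{\tau e^\theta})\le e^{-\alpha\beta\theta}h(\lambda_\tau)+4\lambda'_\tau\min\{1,\lambda_\tau\}^{\alpha-1}+\mathbf 1\{\lambda_\tau>1\}.$$

Integrating, we obtain

$$(e^{-\theta}-e^{-\alpha\beta\theta})\,\langle h(\lambda)\rangle\le4\Theta+\langle\min\{1,\lambda\}^2\rangle,\tag{7}$$

where the factor on the left is positive because $\alpha\beta>1$.

It remains to bound $\Theta$. We have $\min\{1,\lambda\}^{\alpha-1}\le\lambda^\rho$ and $\lambda_\tau(y)\le M\tau^{-s}g(y)$, where $g(y)=\mathbb E\,W^n(y|X)^s$. Moreover,

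$$W^n(y|x)^sg(y)^\rho=e^{-nE_0(\rho)}\,\widetilde W^n(y|x)$$

for a memoryless channel $\widetilde W$. This is immediate for $\rho=0$ and follows from symmetry otherwise. Substituting $\tau=U^{1/s}W^n(y|x)$ gives

$$\Theta\le s^{-1}M^\rho e^{-nE_0(\rho)}\,\mathbb P[\text{the cap is not good}],$$

where $x$ is a uniform codeword, $y\sim\widetilde W^n(\cdot|x)$, and $U$ is uniform on $(0,1)$.

Suppose that $x$ has at least $\delta_0n$ letters in $\mathcal X_1$ and at least $\delta_0n$ outside it. The four joint counts of $(x',y')$ then have means of order $n$, and the odds ratio of these means is $e^{s\theta}>e^{\beta\theta}$. The cells differ from the counts by at most $\log(1/U)/(s\theta)$. By Hoeffding's inequality, for small $\delta$ the cap is good except with exponentially small probability.

For small $\delta_0$, the other codewords form an exponentially small fraction of the code. For binary input this follows by counting, since $M\ge e^{nR_0}$. For symmetric $W$ it holds on average over the images of $\mathcal C$ under $\mathcal G$. We may then replace $\mathcal C$ by a suitable image, which changes neither $P_e$ nor $\lambda$.

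Hence $\Theta\le M^\rho e^{-nE_0(\rho)-2cn}$ for some $c>0$ and large $n$. The lemma follows from (6) and (7). ∎

**Theorem 2.** *Let $W$ be admissible.*

*(a) There is $R_1<\mathsf C$ such that, for every $R\in(R_1,\mathsf C)$ and $M=e^{nR+o(n)}$,*

$$P_e^*(n,M)=(1+o(1))\,P_{\rm rc}(n,M).$$

*If $W$ is symmetric, this holds for every $R\in(R_{\rm cr},\mathsf C)$, and both sides equal $(1+o(1))\langle\psi(\lambda)\rangle$.*

*(b) For every $\epsilon\in(0,1)$,*

$$M^*(n,\epsilon)=(1+o(1))\,M_{\rm rc}(n,\epsilon).$$

*Proof.* The output $y_0$ is reachable from all inputs. Hence $\mathsf C<\log|\mathcal X|$, and the sphere-packing exponent $E_{\rm sp}$ is finite and continuous at positive rates. An optimal code may be taken to have distinct codewords, since replacing a repeated word by an unused one cannot increase the error probability. We apply Lemma 1 to such a code.

(a) We have $\min\{1,\lambda\}^2\le e\,\psi(\lambda)$. By (4), it suffices to show that the last term in Lemma 1 is $o(P_e^*)$. The sphere-packing bound [15, Sec. 5.8] states that $P_e^*\ge e^{-nE_{\rm sp}(R)-o(n)}$. In general, take $\rho=0$, $R_0=\mathsf C/2$, and $R_1\in(R_0,\mathsf C)$ with $E_{\rm sp}(R_1)<c$. For symmetric $W$ and $R\in(R_{\rm cr},\mathsf C)$, take $R_0=R/2$ and $\rho\in(0,1)$ with $E_0'(\rho)=R$, so that $E_0(\rho)-\rho R=E_{\rm sp}(R)$.

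(b) Let $M=M^*(n,\epsilon)=e^{n\mathsf C+o(n)}$ and $A=\langle\min\{1,\lambda\}^2\rangle$. Note that $A\le\langle\lambda\rangle=1$. Lemma 1 with $\rho=0$ gives

$$\langle\psi(\lambda)\rangle\le\epsilon+\varepsilon_n'A+e^{-cn}.$$

For $t\ge1$ we have $\psi(t\lambda)/t-\psi(\lambda)\le t\min\{1,\lambda\}^2$. Take $t=\lceil e^{cn/2}\rceil$. The strong converse and (4) give $1-o(1)\le\epsilon+o(1)+tA$. Therefore $e^{-cn}=o(A)$, and $\langle\psi(\lambda)\rangle\le\epsilon+o(A)$.

For $t\in[1/2,1)$ and an absolute constant $c'>0$,

$$\psi(\lambda)-\frac{\psi(t\lambda)}t=\int_t^1\frac{1-(1+u\lambda)e^{-u\lambda}}{u^2}\,du\ \ge\ c'(1-t)\min\{1,\lambda\}^2 .$$

Thus $\langle\psi(t\lambda)/t\rangle\le\epsilon$ for some $t=1-o(1)$ with $tM$ an integer. By (4), $tM\le M_{\rm rc}\le M$. ∎

For symmetric channels, the proof also shows that $M^*(n,\epsilon)$ is asymptotic to the largest $M$ with $\langle\psi(\lambda)\rangle\le\epsilon$.

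## IV. Symmetric Erasure/Error Channels

Consider the $q$-ary channel studied in [2, Sec. IV]. It erases its input with probability $p_{\mathsf e}$ and replaces it by a uniformly chosen different symbol with probability $p$. Assume $0<p/(q-1)<1-p-p_{\mathsf e}$.

**Corollary 1.** *If $q=2$ or $p_{\mathsf e}>0$, the conclusion of Theorem 2(a) holds for all $R\in(R_{\rm cr},\mathsf C)$, and that of Theorem 2(b) holds for all $\epsilon\in(0,1)$.*

*Proof.* The channel is symmetric. For $q=2$, take the two unerased outputs as $y_0,y_1$. For $p_{\mathsf e}>0$, take the erasure and any unerased output. ∎

We now evaluate the constants for the BSC with $0<p<1/2$. Let $V(r)=\sum_{j\le r}\binom nj$ and $\lambda_r=M2^{-n}V(r)$. Let $W_r=p^r(1-p)^{n-r}$, with $W_{n+1}=0$. For $h(0)=0$,

$$\langle h(\lambda)\rangle=\frac{2^n}M\sum_{r=0}^n(W_r-W_{r+1})\,h(\lambda_r).\tag{8}$$

We use two elementary facts. Suppose $r_0/n\to1/(1+\zeta)$ with $\zeta>1$. Then $V(r_0+j)/V(r_0)\to\zeta^j$ for each fixed $j$. Also, $V$ is log-concave, so this ratio is at most $\zeta_n^j$ for all $j$, where $\zeta_n=V(r_0+1)/V(r_0)\to\zeta$.

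**Corollary 2.** *Let $R\in(R_{\rm cr},\mathsf C)$, $M=e^{nR+o(n)}$, $E_0'(\rho)=R$ and $\zeta=((1-p)/p)^{1/(1+\rho)}$. Let $a=\lambda_{r_0}$, where $r_0$ is the largest $r$ with $\lambda_r\le1$. Then*

$$\frac{P_e^*(n,M)}{P_{\rm mc}(n,M)}=\frac{\sum_{j\in\mathbb Z}\zeta^{-(1+\rho)j}\,\psi(a\zeta^j)}{\sum_{j\in\mathbb Z}\zeta^{-(1+\rho)j}\,(a\zeta^j-1)_+}+o(1).$$

*Proof.* Here $r_0/n\to1/(1+\zeta)$, $a$ is bounded away from zero, and $W_{r_0+j}=\zeta^{-(1+\rho)j}W_{r_0}$. Apply Theorem 2(a), (5) and (8). Since $(\lambda-1)_+\le\psi(\lambda)\le\min\{\lambda,\lambda^2\}$ and $0<\rho<1$, both series are dominated by convergent geometric series. ∎

This ratio is bounded away from one, so the meta-converse is not asymptotically tight at any of these rates. Its dependence on $a$ is a lattice effect. Replacing both sums by integrals would give $\Gamma(1-\rho)$.

**Corollary 3.** *Let $\epsilon\in(0,1)$, $\zeta=(1-p)/p$ and $S\sim{\rm Bin}(n,p)$. Write $\epsilon=\mathbb P[S>r_0]+t\,\mathbb P[S=r_0]$ with $t\in[0,1)$. Then*

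$$M^*(n,\epsilon)=\bigl(\Xi^{-1}(t)+o(1)\bigr)\frac{2^n}{V(r_0)},\qquad \Xi(a)=\sum_{j\in\mathbb Z}\Bigl(\min\{1,\zeta^{-j}\}-\frac{1-e^{-a\zeta^j}}{a\zeta^j}\Bigr).$$

*Proof.* Put $a=M2^{-n}V(r_0)$. By (8) and summation by parts,

$$\langle\psi(\lambda)\rangle-\mathbb P[S>r_0]=\sum_r(W_r-W_{r+1})V(r_0)\Bigl(\min\Bigl\{1,\frac{V(r)}{V(r_0)}\Bigr\}-\frac{1-e^{-\lambda_r}}a\Bigr).$$

Let $a$ range over a compact subset of $(0,\infty)$. The last factor is $O(\zeta_n^{2j})$ for $j=r-r_0<0$ and is bounded for $j\ge0$. Also, $(W_{r_0}-W_{r_0+1})V(r_0)\sim\mathbb P[S=r_0]$. The sum is therefore $(\Xi(a)+o(1))\,\mathbb P[S=r_0]$, uniformly in $a$. The function $\Xi$ is continuous and strictly increasing, and $\Xi(a\zeta)=\Xi(a)+1$. The result follows from the remark after Theorem 2. ∎

The same computation gives $M_{\rm mc}$, with $\min\{1,\lambda\}$ in place of $1-e^{-\lambda}$. Plotted against $\log a$, the two versions of $\Xi$ enclose an area per period of

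$$\int_0^\infty\frac{\min\{1,\lambda\}-1+e^{-\lambda}}{\lambda^2}\,d\lambda=0.5772\ldots,$$

which is Euler's constant. Averaged over the phase $t$, the meta-converse thus overestimates $\log M^*(n,\epsilon)$ by Euler's constant in the limit, for every $p$ and $\epsilon$.

## V. Lossy Source Coding

Let $P_{\rm ed}^*(n,M,D)$ be the least probability that a uniform binary word is at distance more than $nD$ from a codebook of size $M$. Put $\lambda=M2^{-n}V(\lfloor nD\rfloor)$. The converse in [16, Th. 15] gives $P_{\rm ed}^*\ge1-\lambda$, and [2] exhibits short quasi-perfect codes that attain it.

**Theorem 3.** *For $0<D<1/2$, $P_{\rm ed}^*(n,M,D)=e^{-\lambda}+o(1)$ uniformly in $M$. Consequently, the smallest codebook with excess-distortion probability at most $\epsilon\in(0,1)$ has size*

$$\Bigl(\log\frac1\epsilon+o(1)\Bigr)\frac{2^n}{V(\lfloor nD\rfloor)} .$$

*Proof.* A random codebook achieves $(1-\lambda/M)^M\le e^{-\lambda}$. For the converse we may assume that $\lambda$ is bounded. Translate the codebook by a uniform word, which does not change its performance.

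Given that a particular codeword covers the source word, each of the two words is marginally uniform. With conditional probability $1-o(1)$, both weights are then within $n^{2/3}$ of $n/2$. In that case the corresponding cap has cells $n_{11},n_{00}\sim n(1-D)/2$ and $n_{10},n_{01}\sim nD/2$, so it is regular.

Now condition on the translation and on the weight of the source word. The irregular caps have expected total density $o(\lambda)$. Theorem 1 and Jensen's inequality complete the proof. ∎

## VI. Discussion

The meta-converse is exact when decoding spheres pack and cover simultaneously [2]. We have shown that, in long codes of positive rate, the spheres must waste as much volume as randomly placed ones. For the BSC above the critical rate, the constant gap between the two classical bounds is therefore due entirely to the converse.

The proof of Theorem 1 uses compactness and gives no rate of convergence, so it yields no numerical bound at a given blocklength. It also uses the fact that changing one coordinate moves a level in one of only two ways. This is the origin of condition 2 in Definition 2. The pure erasure channel, the Z-channel, and the $q$-ary symmetric channel without erasures for $q\ge3$ are not covered. We make no claim at or below the critical rate.

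## Appendix: Proof of Theorem 1

Suppose that the theorem fails. Then there is a sequence of families, with $n\to\infty$, whose uncovered fraction is below $e^{-\lambda}$ by a fixed amount. In particular, $\lambda$ is bounded. We pass to subsequences freely.

The plan is to replace each cap by a much larger one of correspondingly smaller weight. Sums of these weights concentrate (Lemma 4), which produces the exponential. Lemma 6 shows that in any subfamily some caps can be so replaced at negligible cost.

### A. Notation

Constants $C,c>0$ depend only on $\delta$ and the bound on $\lambda$, and subscripts indicate further dependence. All time parameters are fixed while $n\to\infty$. Random variables $\xi_t$, which also depend on $n$, are *negligible* if

$$\lim_{t\to\infty}\limsup_{n\to\infty}\mathbb P[|\xi_t|>\eta]=0\quad\text{for every }\eta>0 .$$

Let $Y_0$ be uniform on $\mathcal J_k$. Obtain $Y_{t+1}$ from $Y_t$ by adding a uniformly chosen new element if $t$ is even, and by deleting a uniformly chosen element if $t$ is odd. Given $Y_t$, the word $Y_{t-1}$ follows the same rule. Put $\mathcal F_t=\sigma(Y_t,Y_{t+1},\dots)$ and $\mathbb E_t=\mathbb E[\,\cdot\,|\mathcal F_t]$. **Martingales and stopping times always refer to decreasing $t$.**

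Index the caps by their centers $x\in\mathcal C$, allowing repetitions. The cap $B_x$ has level $\ell_x(y)$, odds ratio $\zeta_x$ and indicator $b_x$. Put $p_x=n_{11}/k$ and $p'_x=n_{10}/(n-k)$, so that $\zeta_x=p_x(1-p'_x)/(p'_x(1-p_x))$. Functions written without an argument are evaluated at $Y_0$. Define

$$f_x=\min\{\zeta_x^{2\ell_x},\zeta_x^{\ell_x/2}\},\qquad w_t(x)=\mathbb E_tf_x,\qquad w_t(\mathcal S)=\sum_{x\in\mathcal S}w_t(x),\qquad Z_t=w_t(\mathcal C).$$

Then $b_x\le f_x\le\zeta_x^{\ell_x}$. By (2), for $t\ge1$,

$$\mathbb EZ_0\le C,\qquad \mathbb E\sum_xf_x\mathbf 1\{|\ell_x|>t\}\le Ce^{-ct},\qquad \mathbb E\sum_x\zeta_x^{\ell_x}\mathbf 1\{|\ell_x|\le t\}\le Ct.\tag{9}$$

Let $\omega^1(x,u;y)$ be the covariance of the bits $x_i$ and $u_i$ for $i$ uniform in $y$. Let $\omega^0(x,u;y)$ be the covariance for $i$ uniform outside $y$. Write $\omega_t(x,u)$ for $|\omega^0|+|\omega^1|$ evaluated at $Y_t$. These quantities change by $O(1/n)$ in one step.

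Let $\varphi_x$ be a nondecreasing function of $\ell_x$. Each step moves a level by at most one in a prescribed direction, so $\mathbb E_t\varphi_x$ is nondecreasing in $\ell_x(Y_t)$. Given $Y_t$, the variable $\mathbb E_{t-1}\varphi_x$ takes two values, according to the bit of $x$ at the changed coordinate. Call their absolute difference $\Delta_t\varphi_x$. For two such functions,

$${\rm Cov}\bigl(\mathbb E_{t-1}\varphi_x,\ \mathbb E_{t-1}\varphi'_u\ \big|\ \mathcal F_t\bigr)=\omega^{t\bmod2}(x,u;Y_t)\ \Delta_t\varphi_x\ \Delta_t\varphi'_u.\tag{10}$$

Two words with consecutive levels may be taken to differ by a transposition of coordinates. Couple the chains started from them through this transposition. At time $0$ their levels differ by at most one, and the difference is unchanged with probability $1-O(t/n)$. Consecutive values of $f_x$ have ratio between $\sqrt{1+\delta}$ and $\kappa=\delta^{-4}$. Hence, for large $n$,

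$$\kappa^{-1}\le\frac{w_{t-1}(x)}{w_t(x)}\le\kappa,\qquad c\,w_t(x)\le\Delta_tf_x\le\kappa\,w_t(x).\tag{11}$$

If only one value of the bit is possible, the covariances in (10) vanish, and we set $\Delta_tf_x=w_t(x)$.

### B. Pairs of caps

**Lemma 2.** *For each fixed $t$, the variable*

$$\nu_t=\sum_{x,u}w_t(x)w_t(u)\bigl[(-\omega^0)_++(-\omega^1)_+\bigr](x,u;Y_t)$$

*tends to zero in probability.*

*Proof.* By (11) we may take $t=0$. Complementing all words exchanges $\omega^0$ and $\omega^1$. Since $Z_0$ has bounded mean, it suffices to show, for fixed $\eta>0$, that $\sum f_xf_u$ over the pairs with $\omega^1<-\eta$ tends to zero in probability.

Add $T$ random new elements to $Y_0$ to obtain $\widetilde Y$. Given $\widetilde Y$, the word $Y_0$ results from $T$ deletions, which are independent up to total variation $O(T^2/n)$. Deleting $i$ multiplies $\zeta_x^{\ell_x}$ by $\zeta_x^{-x_i}$.

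For caps with $|\ell_x(\widetilde Y)|\le2T$, put $h_x=\mathbb E[\zeta_x^{\ell_x}|\widetilde Y]$. If two of them have $\omega^1(x,u;\widetilde Y)<-\eta/2$, their multipliers have covariance at most $-c\eta$. For large $n$ it follows that

$$\mathbb E[f_xf_u\,|\,\widetilde Y]\le2(1-c\eta)^Th_xh_u .$$

By (9), $\sum_xh_x$ has mean at most $CT$, and the remaining caps have total $f$-weight of mean at most $Ce^{-cT}$. Let $n\to\infty$ and then $T\to\infty$. ∎

**Lemma 3.** *Along a subsequence, the following hold.*

*(a) If $M_t$ is $Z_t$ or $N_t=\mathbb E_t\sum_xb_x$, then for every $\eta>0$,*

$$\lim_{t\to\infty}\ \sup_{T\ge t}\ \limsup_{n\to\infty}\ \mathbb P\Bigl[\max_{t\le s\le T}|M_s-M_T|>\eta\Bigr]=0 .$$

*(b) $\sum_{x,u}w_t(x)w_t(u)\,\omega_t(x,u)$ is negligible.*

*(c) Put $\Gamma_t(\eta)=\sum_{x,u}w_t(x)w_t(u)\mathbf 1\{\omega_t(x,u)>\eta\}$. There is a sequence $\eta_n\to0$, with $n\eta_n\to\infty$, such that $\Gamma_t(\eta_n)$ is negligible.*

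*Proof.* (a) By Jensen's inequality, $\mathbb Ee^{-M_t}$ is nonincreasing in $t$. Choose the subsequence so that it converges to some $\mu_t$ for each $t$. Let $\sigma$ be the largest $s\in[t,T]$ with $|M_s-M_T|>\eta$, or $t$ if there is none. Then

$$\mathbb E\bigl[e^{-M_\sigma}-e^{-M_T}+e^{-M_T}(M_\sigma-M_T)\bigr]\le\mu_t-\inf_s\mu_s+o(1).$$

The integrand is nonnegative. It is bounded away from zero when $M_T\le K$ and $|M_\sigma-M_T|>\eta$. Since $\mathbb P[M_T>K]\le C/K$, part (a) follows.

(b) By (10) and (11),

$$\sum_{x,u}w_t(x)w_t(u)\,|\omega^{t\bmod2}(x,u;Y_t)|\le C\bigl({\rm Var}(Z_{t-1}|\mathcal F_t)+\nu_t\bigr).$$

The variance is negligible by (a), because $|Z_{t-1}-Z_t|\le\kappa Z_t$. The other covariance is handled at time $t+1$ and transferred to time $t$ by (11).

(c) Choose the subsequence so that $\mathbb E[\Gamma_t(\eta)/(1+Z_t^2)]$ has a limit $g_t(\eta)$ for all $t$ and all rational $\eta>0$. This limit is bounded and monotone in $\eta$. Let $\eta_n\to0$ so slowly that $n\eta_n\to\infty$ and

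$$\mathbb E\bigl[\Gamma_t(\eta_n/2)/(1+Z_t^2)\bigr]\to g_t(0+)\quad\text{for every }t.$$

Fix $K\ge1$, $t<T$ and a rational $\eta>0$. Let $H_s$ be the sum of $w_s(x)w_s(u)$ over the pairs with $\eta_n<\omega_T(x,u)\le\eta$. By (10), $\mathbb E_sH_{s-1}\ge H_s-C\nu_s$. Also, $H_t\le\Gamma_t(\eta_n/2)-\Gamma_t(2\eta)$ for large $n$.

Stop at the largest $\sigma\in[t,T]$ with $Z_\sigma>K+1$, or at $t$ if there is none. Before stopping, $\nu_s$ is bounded, so Lemma 2 applies in mean. We obtain

$$\mathbb E[H_T;\,Z_T\le K]\le CK^2\bigl(g_t(0+)-g_t(2\eta)+\mathbb P[Z_T\le K,\ \sigma>t]\bigr)+o(1).$$

By (a), the probability is small for large $t$, uniformly in $T$. Next choose $\eta$ to make the difference of limits small. Finally, $\Gamma_T(\eta_n)=H_T+\Gamma_T(\eta)$, and $\Gamma_T(\eta)$ is negligible by (b). ∎

### C. Enlarged caps

For an integer $m$, define

$$v_x(y)=\mathbb E[b_x\,|\,Y_{2m}=y],\qquad D_x=\mathbf 1\{b_u=1\text{ for some }u\text{ with }\omega_0(x,u)>2\eta_n\}.$$

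The function $v_x$ is nondecreasing in the level. It satisfies $v_x\le\kappa^{2m}f_x$ and $\mathbb E\sum_xv_x=\lambda$.

**Lemma 4.** *For every $\eta>0$ there is $m$ with the following property. For all large $T$, and then all large $n$, there is $\Omega\in\mathcal F_T$ with $\mathbb P[\Omega]\ge1-\eta$ such that*

$$\mathbb E\Bigl[\mathbf 1_\Omega\sum_xv_xD_x\Bigr]\le\eta,\qquad \mathbb E\Bigl|\mathbf 1_\Omega\sum_x\xi_x\,(v_x-\mathbb E_{\tau_x}v_x)\Bigr|\le\eta.\tag{12}$$

*The second bound holds for all stopping times $\tau_x\in[0,T]$ and all $\mathcal F_{\tau_x}$-measurable $\xi_x\in[0,1]$.*

*Proof.* Put $X_s=\mathbb E_s\sum_xv_x$. Define $Z'_s\ge X_s$ in the same way, with $f_x$ in place of $b_x$. The process $(X_s,Z'_s)$ has the law of $(N_{s+2m},Z_{s+2m})$. By Lemma 3(a), there are $\delta_m\to0$ such that, for every $T$ and large $n$, both $X$ and $Z'$ stay within $\delta_m$ of their values at $T$ throughout $[0,T]$, except with probability $\delta_m$.

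Let $\Omega=\{Z_T\le K,\ Z'_T\le K\}$, with $K$ so large that $\mathbb P[\Omega]\ge1-\eta$. For $K'>K$, let $\sigma$ be the largest $s\le T$ with $Z_s>K'$ or $Z'_s>K+1$, or $0$ if there is none. On $\Omega$, (11) gives $N_\sigma\le\kappa K'$ and $X_\sigma\le\kappa(K+1)$. Using the maximal inequality for $Z$, we get, for large $m$,

$$\begin{aligned}e_1&:=\mathbb E[X_0;\Omega,\sigma>0]=\mathbb E[X_\sigma;\Omega,\sigma>0]\le\kappa(K+1)(K/K'+\delta_m),\\ e_2&:=\mathbb E[(X_\sigma-X_T)^2;\Omega]\le\delta_m^2+\kappa^2(K+1)^2\delta_m .\end{aligned}$$

The second sum in (12) is a martingale transform with coefficients in $[0,1]$. Stopping it at $\sigma$ changes it by at most $2e_1$ in $L^1(\Omega)$. By (10), the conditional variance of each increment exceeds that of the corresponding increment of $X$ by at most $C_m\nu_s$. By Lemma 2, the second expectation in (12) is thus at most $2e_1+\sqrt{e_2}+o(1)$.

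For the first expectation, let $H_s$ be the sum of $(\mathbb E_sv_x)(\mathbb E_sb_u)$ over the pairs with $\omega_T(x,u)>\eta_n$. Then $\sum_xv_xD_x\le\min\{H_0,X_0\}$. By (10), the drift of $H$ exceeds the conditional covariance of the increments of $X$ and $N$ by at most $C_m\nu_s$. Summing until $\sigma$ and applying the Cauchy–Schwarz inequality gives

$$\mathbb E\Bigl[\mathbf 1_\Omega\sum_xv_xD_x\Bigr]\le e_1+\mathbb E[H_T;\Omega]+\kappa K'\sqrt{e_2}+o(1).$$

On $\Omega$ we have $H_T\le\min\{K^2,\kappa^{2m}\Gamma_T(\eta_n)\}$. Choose $K'$ large, then $m$, and then $T$ by Lemma 3(c). ∎

### D. Replacing some of the caps

Put $\rho_x(i)=\zeta_x^{-x_i}(1-p'_x)/(1-p_x)$. Functions on $\mathcal J_k$ are extended by zero to other words. The next lemma says that, after long smoothing, prescribing the last deleted coordinate $i$ acts on any function dominated by $f_x$ as multiplication by $\rho_x(i)$.

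**Lemma 5.** *There are numbers $\varrho_t\to0$ such that, for even $t$, large $n$, and all $\mathcal F_t$-measurable choices of functions $G_x$ with $|G_x|\le f_x$,*

$$\mathbb E\ \frac1k\sum_{i\in Y_t}\sum_x\Bigl|\mathbb E_t\bigl[G_x(Y_1\setminus i)-\rho_x(i)\,G_x(Y_0)\bigr]\Bigr|\le\varrho_t .$$

*Proof.* Each $x$ contributes at most $Cw_t(x)$. By (9), the caps with $|\ell_x(Y_t)|>2t$ contribute at most $Ce^{-ct}$ in mean. Fix any other $x$, and condition on $\mathcal F_t$.

Replace the $t$ changed coordinates by independent uniform draws from $Y_t$ and its complement, and set $G_x=0$ if a draw is repeated. This causes an error of at most $C_tw_t(x)/n$. Now $G_x(Y_0)$ is symmetric in the deleted coordinates $I_1,\dots,I_{t/2}$, and $\mathbb E_tG_x(Y_1\setminus i)$ is its conditional mean given $I_{t/2}=i$.

Let $\varphi(i)$ be the sign of the $i$th term. By symmetry, the contribution of $x$ equals $\mathbb E_t[G_x(Y_0)A]$, where

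$$A=\frac2t\sum_j\varphi(I_j)-\frac1k\sum_{i\in Y_t}\rho_x(i)\varphi(i).$$

Up to the error above, this is at most $t^{-1/4}w_t(x)+C\,\mathbb E_t[\zeta_x^{\ell_x};\,|A|>t^{-1/4}]$.

A deletion multiplies $\zeta_x^{\ell_x}$ by a factor of mean $(1-p_x)/(1-p'_x)+o(1)$. An addition multiplies it by a factor with the reciprocal mean, up to $o(1)$. The law weighted by $\zeta_x^{\ell_x(Y_0)}$ therefore has total mass $(1+o(1))\zeta_x^{\ell_x(Y_t)}$. Under this law the $I_j$ are independent with density $\rho_x+o(1)$. Hoeffding's inequality bounds the second term by $Ce^{-c\sqrt t}\zeta_x^{\ell_x(Y_t)}$. Sum over $x$ using (9). ∎

For $\mathcal S\subset\mathcal C$, let $\chi(\mathcal S)$ be the indicator that no cap of $\mathcal S$ contains $Y_0$.

**Lemma 6.** *For each $m$ there is $C_m$ with the following property. Let $\eta,\eta'\in(0,1)$, $0<g<\delta^2\eta/2$ and $t_0\ge0$. For all large even $T$, then all large $n$, and every $\mathcal F_T$-measurable $\mathcal S\subset\mathcal C$, the following holds with probability at least $1-\eta'$. Either $w_T(\mathcal S)<\eta$, or there are $s\in(t_0,T]$ and $\mathcal E\subset\mathcal S$ such that*

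$$g\le w_s(\mathcal E)\le\kappa g,\qquad \mathbb E_s\bigl[\chi(\mathcal S\setminus\mathcal E)-\chi(\mathcal S)\bigr]\le\mathbb E_s\sum_{x\in\mathcal E}v_x\bigl(\chi(\mathcal S)+D_x\bigr)+C_mg^2 .\tag{13}$$

In (13), $\mathcal E$ is held fixed inside $\mathbb E_s$. For each $s$, the existence of such a set is therefore an $\mathcal F_s$-measurable event.

*Proof.* We shall find two coordinates on which all but a small, prescribed weight of the centers agree. Exchanging them shifts the levels of those few caps and leaves all other levels unchanged.

*Step 1: A telescoping identity.* At bounded levels, two steps of the chain raise $\ell_x$ with probability $p'_x(1-p_x)$ and lower it with probability $p_x(1-p'_x)$, up to errors of order $1/n$. Let $\mathsf P$ be the random walk with exactly these probabilities. Their ratio is $1/\zeta_x$, so for any function $\varphi$,

$$(\varphi-\mathsf P\varphi)(\ell)=\Phi(\ell)-\zeta_x^{-1}\Phi(\ell+1),\qquad \Phi(\ell)=p_x(1-p'_x)\bigl(\varphi(\ell)-\varphi(\ell-1)\bigr).$$

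Sum this over $\varphi=\mathsf P^j\mathbf 1\{\ell\ge0\}$, $0\le j<m$. We obtain a function $\Psi_x$, bounded by $m$ and supported on $[-m,m]$, with

$$b_x-v_x=\Psi_x(\ell_x)-\zeta_x^{-1}\Psi_x(\ell_x+1)+O(C_m/n)f_x.\tag{14}$$

Write $u\perp x$ if $\omega_T(x,u)\le3\eta_n$. For such pairs and $s\le T$, (10) and (11) give

$$\mathbb E_s[f_xf_u]\le(1+o(1))\,w_s(x)w_s(u).\tag{15}$$

Let $F_x(y)$ be the indicator that no $u\in\mathcal S$ with $u\perp x$ covers $y$. Put $G_x=\Psi_x(\ell_x)F_x$ and $G'_x=\Psi_x(\ell_x+1)F_x$. Both are bounded by $C_mf_x$. Define

$$U_s(i)=\sum_{x\in\mathcal S}\ \sum_{G\in\{G_x,G'_x\}}\Bigl|\mathbb E_s\bigl[G(Y_1\setminus i)-\rho_x(i)G(Y_0)\bigr]\Bigr| .$$

For fixed $i$, this is a submartingale on $1\le s\le T$.

*Step 2: Choice of two coordinates.* Given the whole path, let $I$ be uniform in $Y_T$. For even $t_0$, Lemma 5 gives $\mathbb EU_{t_0}(I)\le C_m\varrho_{t_0}+o(1)$, since $Y_T$ and $Y_{t_0}$ differ in at most $T$ places. We may increase $t_0$. By Doob's inequality, we can thus assume that $t_0$ is even and

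$$\mathbb P\Bigl[\max_{t_0\le s\le T}U_s(I)>g^2\Bigr]\le\eta'\delta^2/24 .\tag{16}$$

Let $\mathcal T=\{x:|\ell_x(Y_{t_0})|\le h\}$. By (9), we can choose $h$ and $Q$, independently of $T$, so that $w_{t_0}(\mathcal C\setminus\mathcal T)<g$ and $2^{|\mathcal T|}\le Q$, except with probability $\eta'/3$.

Partition the coordinates $i\in Y_T$ into classes according to the pattern $(x_i)_{x\in\mathcal T}$. Let $J$ be uniform in the class of $I$. Given the path, $J$ is also uniform in $Y_T$, so (16) holds for $J$. Put

$$\mathcal E=\{x\in\mathcal S:\ x_I\ne x_J\}.$$

This set avoids $\mathcal T$, so $w_{t_0}(\mathcal E)<g$.

We next show that $\mathcal E$ is heavy at time $T$ with positive probability. Let $\tilde x$ be the centered function $i\mapsto x_i$ in $L^2$ of the uniform law on $Y_T$. Let $\Pi$ be the projection onto functions constant on classes. Then

$$\mathbb E[w_T(\mathcal E)\,|\,\text{path}]=2\sum_{x\in\mathcal S}w_T(x)\bigl(\|\tilde x\|^2-\|\Pi\tilde x\|^2\bigr).$$

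Since $\Pi$ has rank at most $Q$, the Cauchy–Schwarz inequality for the Hilbert–Schmidt norm gives

$$\sum_xw_T(x)\|\Pi\tilde x\|^2\le\Bigl(Q\sum_{x,u}w_T(x)w_T(u)\,\omega^1(x,u;Y_T)^2\Bigr)^{1/2}.$$

This is negligible as $T\to\infty$, by Lemma 3(b). Also, $\|\tilde x\|^2=p_x(1-p_x)+o(1)\ge\delta^2$ whenever $|\ell_x(Y_T)|\le\sqrt n$. The other caps have vanishing weight by (9).

Take $T$ large and discard a further set of paths of probability $\eta'/3$. Then $w_T(\mathcal S)\ge\eta$ implies $\mathbb E[w_T(\mathcal E)|\text{path}]\ge\delta^2w_T(\mathcal S)$. Since $w_T(\mathcal E)\le w_T(\mathcal S)$, it follows that $w_T(\mathcal E)\ge g$ with conditional probability at least $\delta^2/2$.

By (16), outside a third set of paths of probability $\eta'/3$, the conditional probability that $I$ or $J$ violates $\max_sU_s\le g^2$ is at most $\delta^2/4$. The conditional probability that the path changes coordinate $I$ or $J$ during $[0,T]$ is $O(T/n)$.

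On every remaining path with $w_T(\mathcal S)\ge\eta$, we can therefore fix two unchanged coordinates $i,j$ with

$$\max_{t_0\le s\le T}\max\{U_s(i),U_s(j)\}\le g^2,\qquad w_{t_0}(\mathcal E)<g\le w_T(\mathcal E).$$

Let $s>t_0$ be the smallest time with $w_s(\mathcal E)\ge g$. By (11), $w_s(\mathcal E)\le\kappa g$.

*Step 3: Exchanging the coordinates.* From now on $i,j,\mathcal E,s$ are fixed. We use only the $\mathcal F_s$-measurable facts that $i,j\in Y_s$, that $U_s(i),U_s(j)\le g^2$, and that $w_s(\mathcal E)\le\kappa g$.

Take $x\in\mathcal E$, say with $x_i=0$ and $x_j=1$; the other case is symmetric. Suppose $i,j\in Y_1$, which fails with conditional probability $O(T/n)$. Then $\ell_x(Y_1\setminus i)=\ell_x(Y_1\setminus j)+1$. Every cap in $\mathcal S\setminus\mathcal E$ has the same level at these two words. Thus $F_x$ can differ at the two words only if some $u\in\mathcal E$ with $u\perp x$ has $\ell_u(Y_1)=0$. Consequently

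$$\bigl|G_x(Y_1\setminus i)-G'_x(Y_1\setminus j)\bigr|\le C_m\sum_{u\in\mathcal E,\ u\perp x}f_xf_u .$$

Take $\mathbb E_s$ and sum over $x\in\mathcal E$. By (15), the total is at most $C_mg^2$.

By the bounds on $U_s$, we may replace the two conditional means by $\rho_x(i)\mathbb E_sG_x$ and $\rho_x(j)\mathbb E_sG'_x$, at a total cost of $2g^2$. Now $\rho_x(i)=\zeta_x\rho_x(j)\ge1$, so (14) yields

$$\sum_{x\in\mathcal E}\bigl|\mathbb E_s[(b_x-v_x)F_x]\bigr|\le C_mg^2 .\tag{17}$$

Finally, we have the pointwise inequalities

$$\chi(\mathcal S\setminus\mathcal E)-\chi(\mathcal S)\le\sum_{x\in\mathcal E}b_xF_x+\sum_{x,u\in\mathcal E,\ u\perp x}b_xb_u,\qquad F_x\le\chi(\mathcal S)+D_x .$$

Together with (15) and (17), they give (13). ∎

### E. Conclusion

Fix $\eta\in(0,1)$ with $1/\eta$ an integer, and take $m$ from Lemma 4 with accuracy $\eta^2$. Choose $g<\delta^2\eta/2$ so that $C_mg\le\eta$ and $\kappa^{2m+1}g\le\eta$. Put $L=\lceil1/(g\eta)\rceil$ and $\eta'=\eta/L$. Choose times $0=T_L<\dots<T_0$ so that Lemma 6 applies on each interval $(T_r,T_{r-1}]$ and Lemma 4 applies at $T_0$, with event $\Omega$.

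Start with $\mathcal S_0=\mathcal C$. At stage $r$, let $\tau_r$ be the largest $s\in(T_r,T_{r-1}]$ at which some subset of $\mathcal S_{r-1}$ satisfies (13). Let $\mathcal E_r$ be the first such subset in a fixed order. If there is none, put $\tau_r=T_r$ and $\mathcal E_r=\emptyset$. Set $\mathcal S_r=\mathcal S_{r-1}\setminus\mathcal E_r$ and $\chi_r=\chi(\mathcal S_r)$. Each $\tau_r$ is a stopping time, and $\mathcal E_r$ is $\mathcal F_{\tau_r}$-measurable.

The sets $\mathcal E_r$ are disjoint, so $\mathbb E\sum_rw_{\tau_r}(\mathcal E_r)\le\mathbb EZ_0\le C$. The expected number of nonempty $\mathcal E_r$ is therefore at most $C/g$, and all $L$ are nonempty with probability at most $C\eta$. By Lemma 6, some stage thus begins with $w_{T_{r-1}}(\mathcal S_{r-1})<\eta$, except with probability $C\eta$. Conditioning at the first such stage gives

$$\mathbb E[1-\chi_L]\le C\eta .\tag{18}$$

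Put $V_r=\sum_{x\in\mathcal E_r}v_x$, $\lambda_r=\mathbb E_{\tau_r}V_r\le\eta$, and $a_r=\exp(-\lambda_1-\dots-\lambda_r)$. Since $a_{r-1}-a_r\ge a_r\lambda_r$,

$$a_L\chi_L-\chi_0\le\sum_ra_r\,(\chi_r-\chi_{r-1}-\lambda_r\chi_{r-1}).$$

Multiply by $\mathbf 1_\Omega$ and take expectations. Using (13), the bound on the number of nonempty $\mathcal E_r$, and the first part of (12), we obtain

$$\mathbb E[\mathbf 1_\Omega(a_L\chi_L-\chi_0)]\le\mathbb E\Bigl[\mathbf 1_\Omega\sum_ra_r(V_r-\lambda_r)\chi_{r-1}\Bigr]+C\eta .\tag{19}$$

The indicators $\chi_{r-1}$ are nondecreasing in $r$. The sum on the right is therefore either empty or of the form $\sum_{r\ge r_0}a_r(V_r-\lambda_r)$. Define

$$S_j=\sum_ra_r\mathbf 1\{a_r\le j\eta\}(V_r-\lambda_r),\qquad j=1,\dots,1/\eta .$$

For $j=\lceil a_{r_0}/\eta\rceil$, the indices $r<r_0$ with $a_r\le j\eta$ satisfy $\sum a_r\lambda_r\le2\eta$. Indeed, the first term is at most $\eta$, and the others are bounded by a telescoping sum of at most $\eta$. Since $V_r\ge0$, the sum in (19) is at most $\max_j|S_j|+2\eta$.

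Each $S_j$ has the form of the second sum in (12), with $\tau_x=\tau_r$ for $x\in\mathcal E_r$, and $\tau_x=\xi_x=0$ for $x\in\mathcal S_L$. Hence $\mathbb E|\mathbf 1_\Omega S_j|\le\eta^2$, and the right side of (19) is at most $C\eta$.

Finally, $\mathbb E\sum_r\lambda_r\le\mathbb E\sum_xv_x=\lambda$, so $\mathbb Ea_L\ge e^{-\lambda}$ by Jensen's inequality. With (18) and (19), this gives

$$\mathbb P\Bigl[Y_0\notin\bigcup_xB_x\Bigr]=\mathbb E\chi_0\ge e^{-\lambda}-C\eta$$

for large $n$ along the subsequence. Since $\eta$ is arbitrarily small, this contradicts the choice of the families. ∎
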